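\documentclass[10pt,leqno]{amsart}
\usepackage{amsfonts,amssymb,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title[Kantorovich potentials for the Coulomb cost]
{Optimal transport with Coulomb cost: Uniform bounds and local density
approximation for the Kantorovich potential}
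\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The multi-marginal optimal transport problem with Coulomb cost in $\R^3$ is
studied for an arbitrary number of particles. For a bounded density $n$, the
Kantorovich potential is shown to differ from the Hartree potential by at most
$C\|n\|_\infty^{1/3}$, and the particles of every optimal configuration are shown
to be at least $C^{-1}\|n\|_\infty^{-1/3}$ apart, with a universal constant $C$.
Both estimates follow from the optimality conditions and a domination principle.
They are then used to prove the local density approximation for the
exchange-correlation potential of slowly varying densities.
\end{abstract}

\maketitle

\section{Introduction}

We study the optimal transport problem with $N$ marginals and Coulomb cost,
\begin{equation}\tag{P}\label{eq:P}
\left\{\quad
\begin{aligned}
 \min \quad & \int \sum_{1\le i<j\le N}\frac{1}{|x_i-x_j|}\dd\PP(x_1,\dots,x_N)\\
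 \text{w.r.t.}\quad & \text{probability measures $\PP$ on $(\R^3)^N$},\\
 \text{s.t.}\quad & \text{the $N$ marginals of $\PP$ add up to $n$}.
\end{aligned}
\right.
\end{equation}
The datum $n$ is a non-negative measure of mass $N$, the electron density, and the
optimal value is denoted by $F(n)$. Problem \eqref{eq:P} describes strictly
correlated electrons and is the strong interaction limit of density functional
theory, see \cite{SGS,BDG,CFK} and the survey \cite{FGG}. Its Kantorovich
potential $v$ is the derivative of $F$ at $n$. If $U^n=|\cdot|^{-1}*n$ denotes the
Hartree potential, then $v-U^n$ is the \emph{exchange-correlation potential}. It is
this function, rather than the energy, that enters the Kohn--Sham equations,
cf.\ \cite{MG}.

The behavior of the energy for large $N$ is well understood. The Lieb--Oxford
inequality \cite{LO} bounds the difference between $F(n)$ and the Hartree energy by
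a multiple of $\int n^{4/3}$. For slowly varying densities, this difference is
asymptotic to $c_0\int n^{4/3}$, where $c_0<0$ is the energy of the uniform
electron gas, see Lewin, Lieb, and Seiringer \cite{LLS18,LLS20} and Cotar and
Petrache \cite{CP1}. This is the \emph{local density approximation}. Formal
differentiation predicts
\begin{equation}\label{eq:LDAintro}
 v-U^n\approx \tfrac43\,c_0\,n^{1/3}+\text{const}.
\end{equation}
Convexity of $F$ does not justify this step, because the Hartree term is of much
larger order than the error in the energy asymptotics.

Far less is known about the potential and the optimal plans. For fixed $N$, a bounded
Lipschitz potential exists and optimal plans stay away from the diagonal, see
\cite{DP,BCD,CDS}. The constants in these results deteriorate with $N$ and do not
capture the natural length $\|n\|_\infty^{-1/3}$. Lelotte \cite{Lel1,Lel2}
represented $v$ as the potential of a non-negative \emph{dual charge} and determined
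its behavior at infinity. Kantorovich potentials have also been used recently to
study optimizers of the Lieb--Oxford inequality \cite{DL}. To the best of our
knowledge, it has remained open whether \eqref{eq:LDAintro} holds, whether $v-U^n$
even has the predicted size, and whether the particles are separated at the natural
length. We answer these three questions affirmatively. For all $N\ge2$, all bounded
densities, and all optimal configurations, we show that
\begin{equation}\label{eq:mainintro}
 \|v-U^n\|_\infty\le C\,\|n\|_\infty^{1/3},\qquad
 \min_{i\ne j}|x_i-x_j|\ge C^{-1}\|n\|_\infty^{-1/3}
\end{equation}
with a universal constant $C$, and we prove \eqref{eq:LDAintro} in $L^p$ for every
$p<\infty$.

Our approach is borrowed from the work of Meyer and Wachsmuth \cite{MW} on optimal
control of the Poisson equation with transport regularization. There, the Kantorovich
potential solves a Poisson equation, and each point in the support of the control
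minimizes the sum of cost and potential. The sign of the Laplacian at such a minimum
bounds the state on the support, and the Maria--Frostman domination principle
extends the bound to the whole domain. We apply these two steps to each optimal
configuration of \eqref{eq:P}. For charges in a \emph{given} background of bounded
density, the first step is Lieb's separation argument, see \cite{LRY,PS}. In our
case, the background is the unknown dual charge, and the two steps only return a
bound that is linear in the quantity to be estimated. We therefore apply them once
more, after averaging over the optimal plan. The marginal constraint then turns the
linear bound into a sublinear one, which closes the estimate.

After fixing the notation in Section~\ref{sec:setting}, we select a superharmonic
potential in Section~\ref{sec:existence}. Section~\ref{sec:opt} contains the
optimality conditions and the domination principle for a single configuration. The
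averaging argument is carried out in Section~\ref{sec:bound} and gives the first
estimate in \eqref{eq:mainintro}. The second one is derived in
Section~\ref{sec:sep}, along with a bound on charge fluctuations. In
Section~\ref{sec:gc}, we let the number of particles vary and compare \eqref{eq:P}
with its grand-canonical relaxation. Section~\ref{sec:lda} is devoted to
\eqref{eq:LDAintro}. It relies on a lower bound for the jellium energy, which is
proved in Appendix~\ref{sec:jellium}.

\section{Notation and standing assumptions}\label{sec:setting}

We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $w(x)=1/|x|$. For a finite measure
$\mu$ on $\R^3$, we set $U^\mu=w*\mu$ and $D(\mu)=\frac12\int U^\mu\dd\mu$, so that
$-\Delta U^\mu=4\pi\mu$. Measures are identified with their densities, if these exist.
By Newton's theorem,
\begin{equation}\label{eq:newton}
 \text{the mean of $U^\mu$ over $\partial B_R$ equals }
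 \int\min\Big\{\frac1R,\frac1{|y|}\Big\}\dd\mu(y).
\end{equation}
For $r>0$, let $\eta_r=\one_{B_r}/|B_r|$, $w_r=\eta_r*w$, and $\Gamma_r=w-w_r$. Then
\begin{equation}\label{eq:Gamma}
 \Gamma_r(x)=\Big(\frac1{|x|}-\frac{3}{2r}+\frac{|x|^2}{2r^3}\Big)\one_{B_r}(x),
 \qquad U^\mu-\eta_r*U^\mu=\Gamma_r*\mu .
\end{equation}
The function $\Gamma_r$ is non-decreasing in $r$ and satisfies
$0\le\Gamma_r\le w\one_{B_r}$. Moreover, $0\le w_1\le\frac32$, and
$\Gamma_4\ge\frac18$ on $B_2$.

A configuration $X=(x_1,\dots,x_k)$ is identified with the measure
$\sum_i\delta_{x_i}$. Its energy is $V(X)=\sum_{i<j}w(x_i-x_j)$, and $X^i$ denotes $X$
with the point $x_i$ removed. If $\E$ is the expectation with respect to $\PP$, then
the constraint in \eqref{eq:P} reads $\E X=n$. The letter $C$ stands for constants
that may change from line to line. They are universal in
Sections~\ref{sec:existence}--\ref{sec:gc}.

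\begin{assumption}[Standing assumption]\label{assu:standing}
Let $N\ge2$ be an integer, let $n\ge0$ be a measure on $\R^3$ of mass $N$, and let
$\ell>0$ be such that
\begin{equation}\label{eq:ell}
 \int_{B_\ell(x)}\frac{\dd n(y)}{|x-y|}\le\frac1\ell\qquad\forall\,x\in\R^3 .
\end{equation}
\end{assumption}

For a bounded density, one can take $\ell=(2\pi\|n\|_\infty)^{-1/3}$. By H\"older's
inequality, a suitable $\ell$ also exists if $n\in L^p$ with $p>3/2$. Neither compact
support nor a lower bound on $n$ is required. Since $w$ is homogeneous, we may and do
assume $\ell=1$ in the proofs of Sections~\ref{sec:bound}--\ref{sec:gc}. In this case,
\eqref{eq:ell} and a covering argument give
\begin{equation}\label{eq:nlocal}
 n(B_1(x))\le1,\qquad \Gamma_1*n\le1,\qquad \Gamma_4*n\le C .
\end{equation}

\section{Existence of a superharmonic potential}\label{sec:existence}

A bounded function $u\colon\R^3\to\R$ is called \emph{admissible} if
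$\sum_iu(x_i)\le V(X)$ for all $X\in(\R^3)^N$. A \emph{Kantorovich potential} is a
continuous admissible function with $\int u\dd n=F(n)$. As $n$ has no atoms, the
following result from \cite{DP,BCD,CDS} applies.

\begin{theorem}[Duality]\label{thm:duality}
The value $F(n)$ is finite, \eqref{eq:P} has a solution, and a Kantorovich potential
exists.
\end{theorem}

Kantorovich potentials can be modified outside of $\supp(n)$. The next lemma provides
a convenient extension. It is essentially known, cf.\ \cite{BCD,Lel1}, and we include
the short proof.

\begin{lemma}[Dual charge]\label{lem:dualcharge}
For every Kantorovich potential $u$, there are $\kappa\in\R$ and a measure $\nu\ge0$
with $\nu(\R^3)\le N-1$ such that $v:=U^\nu$ is Lipschitz continuous and vanishes at
infinity, and $v+\kappa$ is a Kantorovich potential that equals $u$ on $\supp(n)$.
\end{lemma}

\begin{proof}
For an admissible function $\varphi$, put
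\[
 \varphi^c(x):=\inf_{Y\in(\R^3)^{N-1}}\Big(U^Y(x)+V(Y)-\sum_j\varphi(y_j)\Big).
\]
Then $\varphi^c\ge\varphi$. Choosing points $y_j$ at distance at least one from each
other and from $x$ shows that $\varphi^c$ is bounded. The function
$\varphi+(\varphi^c-\varphi)/N$ is admissible again, as one sees by averaging the
inequalities $\varphi^c(x_i)+\sum_{j\ne i}\varphi(x_j)\le V(X)$ over $i$. Iterating
this operation from $u$ yields an increasing sequence $\varphi_m\le\varphi_m^c\le u^c$
with an admissible limit $\bar u$. Since
$\varphi_m^c-\varphi_m=N(\varphi_{m+1}-\varphi_m)\to0$ pointwise and
$\bar u\le\bar u^c\le\varphi_m^c$, we find $\bar u=\bar u^c$.

Set $c_Y:=V(Y)-\sum_j\bar u(y_j)$ and $\kappa:=\inf_Yc_Y$, and let
$L>\sup\bar u-\kappa$. A configuration with $w(x-y_j)>L$ for some $j$ is irrelevant
for the infimum defining $\bar u^c(x)$, even after truncating $w$ at level $L$. Thus
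\[
 \bar u(x)=\inf_Y\Big(\sum_j\min\{w(x-y_j),L\}+c_Y\Big).
\]
As an infimum of uniformly Lipschitz superharmonic functions, $v:=\bar u-\kappa\ge0$
is Lipschitz and superharmonic. Take a minimizing sequence for $\kappa$ in which every
point converges or tends to infinity. In the limit, we obtain $v\le U^{Z}$ for a
configuration $Z$ of at most $N-1$ points. Hence $v$ vanishes at infinity, the Riesz
decomposition theorem gives $v=U^\nu$, and \eqref{eq:newton} yields
$\nu(\R^3)\le N-1$. Finally, $\bar u\ge u$ and $\int\bar u\dd n\le F(n)=\int u\dd n$
imply $\bar u=u$ on $\supp(n)$.
\end{proof}

We call $v$ a \emph{normalized potential} and $\nu$ its dual charge. By
Lemma~\ref{lem:dualcharge}, every statement on normalized potentials carries over to
all Kantorovich potentials on $\supp(n)$, up to an additive constant.

\section{Optimality conditions and a domination principle}\label{sec:opt}

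In this section, $\nu\ge0$ is any finite measure whose potential $v=U^\nu$ is
continuous and vanishes at infinity. We measure its local size by
\begin{equation}\label{eq:S}
 a_r:=\Gamma_r*\nu=v-\eta_r*v,\qquad S:=\sup_{\R^3}a_4<\infty .
\end{equation}
As $\Gamma_4\ge\frac18$ on $B_2$, a covering argument shows that
\begin{equation}\label{eq:nuball}
 \nu(B_4(z))\le CS\qquad\forall\,z\in\R^3 .
\end{equation}

\begin{definition}
A configuration $X$ of $k\ge1$ distinct points is \emph{stable} if, for every $i$, the
function $h^i:=U^{X^i}-v$ attains its global minimum at $x_i$. In this case, we set
$\lambda_i:=h^i(x_i)$, $\lambda(X):=\max_i\lambda_i$, and
\[
 H_X:=w_1*X-\eta_4*v-\lambda(X).
\]
\end{definition}

Since $h^i$ vanishes at infinity, we have $-\|v\|_\infty\le\lambda(X)\le0$.

\begin{lemma}[Optimality condition]\label{lem:stable}
If $v$ is a normalized potential and $\PP$ solves \eqref{eq:P}, then every
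$X\in\supp(\PP)$ is stable.
\end{lemma}

\begin{proof}
The function $V(X)-\sum_i(v(x_i)+\kappa)$ is non-negative, lower semicontinuous, and has
expectation zero. Therefore it vanishes on $\supp(\PP)$. In particular, it is minimal
there with respect to each single point.
\end{proof}

We now compare $h^i$ with its means around the minimizer $x_i$. This bounds $H_X$ close
to the particles.

\begin{lemma}\label{lem:mean}
Let $X$ be stable. Then
\begin{align}
 U^X-v&\ge\lambda(X)\quad\text{and}\quad H_X\ge0 &&\text{in }\R^3,\label{eq:lower}\\
 \sum_{j\ne i}\Gamma_r(x_i-x_j)&\le a_r(x_i)&&\forall\,i,\ \forall\,r>0,\label{eq:pair}\\
 H_X(z)&\le 8\,a_2(x_i)+\tfrac32\,\nu(B_4(z))+\tfrac32
   &&\text{if }|z-x_i|\le1.\label{eq:near}
\end{align}
\end{lemma}

\begin{proof}
We have $U^X-v\ge h^i\ge\lambda_i$ for every $i$. Moreover,
\begin{equation}\label{eq:scales}
 0\le\eta_1*v-\eta_4*v=(w_1-w_4)*\nu\le\tfrac32\,\nu(B_4(\cdot)),
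\end{equation}
because $w_1-w_4=\Gamma_4-\Gamma_1$ is non-negative and vanishes outside $B_4$. Hence
$H_X\ge\eta_1*(U^X-v)-\lambda(X)\ge0$, which proves \eqref{eq:lower}. By
\eqref{eq:Gamma} and $h^i\ge\lambda_i$,
\[
 0\le\big(\eta_r*(h^i-\lambda_i)\big)(x_i)=a_r(x_i)-\sum_{j\ne i}\Gamma_r(x_i-x_j).
\]
This is \eqref{eq:pair}. If $|z-x_i|\le1$, then $\eta_1(z-\cdot)\le8\,\eta_2(x_i-\cdot)$,
and the last identity with $r=2$ gives $(\eta_1*(h^i-\lambda_i))(z)\le8a_2(x_i)$. Now
\[
 H_X(z)\le\big(\eta_1*(h^i-\lambda_i)\big)(z)+w_1(z-x_i)+(\eta_1*v-\eta_4*v)(z),
\]
and \eqref{eq:near} follows from \eqref{eq:scales}.
\end{proof}

The function $H_X$ belongs to $W^{2,\infty}(\R^3)$, tends to $-\lambda(X)$ at infinity,
and satisfies
\begin{equation}\label{eq:poisson}
 \Delta H_X(z)=\tfrac{3}{64}\,\nu(B_4(z))-3\,X(B_1(z))\quad\text{a.e.}
\end{equation}
If $k>\nu(\R^3)$ and $\overline H_X(R)$ denotes the mean of $H_X$ over $\partial B_R$,
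then \eqref{eq:newton} shows
\begin{equation}\label{eq:infinity}
 R\,\big|\overline H_X(R)+\lambda(X)\big|\le k,\qquad
 \lim_{R\to\infty}R\,\big(\overline H_X(R)+\lambda(X)\big)=k-\nu(\R^3)>0 .
\end{equation}
To spread the bound \eqref{eq:near} over $\R^3$, we use the following elementary form of
the Maria--Frostman principle.

\begin{lemma}\label{lem:max}
Let $f\in C(\R^3)$ have the limit $f_\infty$ at infinity and be subharmonic in the open
set $\{f>M\}$. Then $f\le\max\{M,f_\infty\}$.
\end{lemma}

\begin{proof}
Otherwise, the set of maximizers of $f$ is non-empty and compact. It is also open by the
strong maximum principle, which is impossible.
\end{proof}

\begin{proposition}[Domination]\label{prop:dom}
There is a universal constant $C_1\ge1$ such that, with $M:=C_1(1+S)$, every stable
configuration of $k>\nu(\R^3)$ points satisfies $H_X\le M$ in $\R^3$ and
$-\lambda(X)\le M$.
\end{proposition}

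\begin{proof}
By $a_2\le a_4\le S$ and \eqref{eq:nuball}, the right-hand side of \eqref{eq:near} is at
most $M$ for a suitable $C_1$. Hence $X(B_1(z))=0$ whenever $H_X(z)>M$, and $H_X$ is
subharmonic in $\{H_X>M\}$ by \eqref{eq:poisson}. Lemma~\ref{lem:max} gives
$H_X\le\max\{M,-\lambda(X)\}$. By \eqref{eq:infinity}, $H_X$ exceeds $-\lambda(X)$
somewhere, so this maximum equals $M$.
\end{proof}

\section{Boundedness of the exchange-correlation potential}\label{sec:bound}

From now on, $v$ is a normalized potential, $\nu$ is its dual charge, and $\PP$ solves
\eqref{eq:P}. So far, we have no control of $S$. According to \eqref{eq:near}, $H_X$ can
only be large at a particle where the dual charge is concentrated. The marginal
constraint makes it unlikely to find a particle at such a place. The next lemma
quantifies this observation.

\begin{lemma}[Averaged domination]\label{lem:avg}
Let $\ell=1$ and let $M$ be as in Proposition~\ref{prop:dom}. Then
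$\E H_X(z)\le C\sqrt M$ for all $z\in\R^3$.
\end{lemma}

\begin{proof}
Set $t:=3+\sqrt M$ and $f(z):=\E\,(H_X(z)-t)_+$. By dominated convergence, $f$ is
continuous and tends to $f_\infty:=\E\,(-\lambda(X)-t)_+$ at infinity. Kato's inequality
$\Delta(H_X-t)_+\ge\one_{\{H_X>t\}}\Delta H_X$ and \eqref{eq:poisson} imply, in the sense
of distributions,
\begin{equation}\label{eq:kato}
 \Delta f(z)\ge\tfrac3{64}\,\nu(B_4(z))\,\PP\big(H_X(z)>t\big)
 -3\,\E\big[\one_{\{H_X(z)>t\}}\,X(B_1(z))\big].
\end{equation}
If $H_X(z)>t$ and $x_i\in B_1(z)$, then $8a_2(x_i)+\frac32\nu(B_4(z))\ge t/2$ by
\eqref{eq:near}. Since $\E X=n$, it follows that
\[
 \E\big[\one_{\{H_X(z)>t\}}\,X(B_1(z))\big]
 \le\frac2t\int_{B_1(z)}\Big(8a_2(x)+\tfrac32\nu(B_4(z))\Big)\dd n(x).
\]
For every $y$, \eqref{eq:ell} and \eqref{eq:nlocal} give
\[
 \int_{B_1(z)}\Gamma_2(x-y)\dd n(x)\le\int_{B_1(y)}w(x-y)\dd n(x)+n(B_1(z))\le2,
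\]
and the left-hand side vanishes for $y\notin B_3(z)$. By Fubini's theorem,
$\int_{B_1(z)}a_2\dd n\le2\nu(B_4(z))$. The expectation in \eqref{eq:kato} is thus at most
$35\,\nu(B_4(z))/t$, and we arrive at
\[
 \Delta f(z)\ge\tfrac3{64}\,\nu(B_4(z))\Big(\PP\big(H_X(z)>t\big)-\frac{2240}{t}\Big).
\]
Lemma~\ref{lem:stable} and Proposition~\ref{prop:dom} yield
$f(z)\le M\,\PP(H_X(z)>t)$. Consequently, $f$ is subharmonic in $\{f>2240M/t\}$, and
Lemma~\ref{lem:max} gives
\begin{equation}\label{eq:fmax}
 f\le\max\{2240\,M/t,\ f_\infty\}.
\end{equation}
Suppose that $f_\infty>0$. Then the event $A:=\{-\lambda(X)>t\}$ has positive
probability, and the mean of $f$ over $\partial B_R$ is at least
\[
 \E\big[\one_A\,(\overline H_X(R)-t)\big]
 =f_\infty+\E\big[\one_A\,(\overline H_X(R)+\lambda(X))\big].
\]
By \eqref{eq:infinity} and dominated convergence, this exceeds $f_\infty$ for large $R$.
So either $f_\infty=0$ or $\sup f>f_\infty$. In both cases, \eqref{eq:fmax} implies
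$f\le2240M/t$. Hence $\E H_X\le t+f\le C\sqrt M$.
\end{proof}

\begin{theorem}[Uniform bound]\label{thm:bound}
Under Assumption~\ref{assu:standing}, every normalized potential $v$ and its dual charge
$\nu$ satisfy
\[
 |v-U^n|\le\frac C\ell\quad\text{and}\quad\Gamma_{4\ell}*\nu\le\frac C\ell
 \quad\text{in }\R^3
\]
with a universal constant $C$.
\end{theorem}

\begin{proof}
Let $\ell=1$. Since $\E\,(w_1*X)=U^n-\Gamma_1*n$ and $\eta_4*v=v-a_4$, we have
\begin{equation}\label{eq:identity}
 U^n-v-\E\lambda(X)=\E H_X+\Gamma_1*n-a_4 .
\end{equation}
Taking the expectation in \eqref{eq:lower} shows that the left-hand side is non-negative.
Together with \eqref{eq:nlocal} and Lemma~\ref{lem:avg}, this gives
\[
 S=\sup a_4\le1+C\sqrt{C_1(1+S)} .
\]
As $S$ is finite, it is bounded by a universal constant, and so is $M$. Now
$0\le H_X\le M$ and $-M\le\lambda(X)\le0$, so that \eqref{eq:identity} yields
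$|U^n-v|\le C$.
\end{proof}

\section{Separation and rigidity of optimal configurations}\label{sec:sep}

With the dual charge under control, the estimates of Section~\ref{sec:opt} become
statements on every single optimal configuration.

\begin{theorem}[Separation and screening]\label{thm:sep}
Let $\PP$ solve \eqref{eq:P}. Then every $X\in\supp(\PP)$ satisfies
\[
 \min_{i\ne j}|x_i-x_j|\ge\frac\ell C,\qquad
 \|w_\ell*X-U^n\|_\infty\le\frac C\ell,\qquad
 \max_i\big|U^{X^i}(x_i)-U^n(x_i)\big|\le\frac C\ell
\]
with a universal constant $C$.
\end{theorem}

\begin{proof}
Let $\ell=1$. From \eqref{eq:Gamma} and \eqref{eq:pair}, we get
$|x_i-x_j|^{-1}-\frac38\le\Gamma_4(x_i-x_j)\le S\le C$. Next,
\[
 w_1*X-U^n=H_X+\lambda(X)-a_4+(v-U^n),
\]
and each term on the right is bounded by Proposition~\ref{prop:dom} and
Theorem~\ref{thm:bound}. The third estimate follows from the second one, from
\eqref{eq:pair}, and from the identity
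$U^{X^i}(x_i)=(w_1*X)(x_i)-\frac32+\sum_{j\ne i}\Gamma_1(x_i-x_j)$.
\end{proof}

\begin{corollary}[Charge fluctuations]\label{cor:discrepancy}
For every $X\in\supp(\PP)$ and every ball $B$ of radius $r\ge\ell$, one has
$|X(B)-n(B)|\le C\,(r/\ell)^2$.
\end{corollary}

\begin{proof}
Let $\ell=1$ and $B=B_r$. Choose $\chi\in C_c^\infty(B_{r+2})$ with $0\le\chi\le1$,
$\chi=1$ on $B_{r+1}$, and $|\Delta\chi|\le C$. Then
\[
 \Big|\int\chi\dd(\eta_1*X-n)\Big|
 =\frac1{4\pi}\Big|\int\Delta\chi\,(w_1*X-U^n)\dd x\Big|\le Cr^2 .
\]
The integral on the left differs from $X(B_r)-n(B_r)$ by at most
$(X+n)(B_{r+3}\setminus B_r)$. This is bounded by $Cr^2$ thanks to the separation and
\eqref{eq:nlocal}.
\end{proof}

\begin{remark}
For bounded densities, Theorems~\ref{thm:bound} and~\ref{thm:sep} give
\eqref{eq:mainintro}. Both orders are optimal. Indeed, among $N$ points in a ball of
volume $N$, two are at distance at most $C$. For the potential, optimality follows from
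Theorem~\ref{thm:lda} below with a non-constant profile.
\end{remark}

\section{Variable number of particles}\label{sec:gc}

The domination principle also limits the energy that can be gained by adding particles
to a neutral system. We will need this fact in Appendix~\ref{sec:jellium} as well.

\begin{lemma}\label{lem:adding}
Let $\nu$ and $S$ be as in Section~\ref{sec:opt}, with $\supp(\nu)\subset\overline{B_R}$,
and let $k_0\ge\nu(\R^3)$ be an integer. Then the numbers
\[
 E_k:=\inf_{Y\in(\R^3)^k}\Big(V(Y)-\sum_jU^\nu(y_j)\Big)
\]
satisfy $E_k\ge E_{k_0}-C(1+S)^2(R+1)$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Since points can be sent to infinity, $E_k$ is non-increasing in $k$. Let $k>k_0$ and
suppose that $E_k<E_{k-1}$. Then minimizing sequences are bounded, and $E_k$ is attained
by a configuration $Y$. This configuration is stable and satisfies
$\lambda(Y)\le E_k-E_{k-1}<0$. All its points lie in $\overline{B_R}$. Otherwise, some
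$h^i$ would be harmonic in the connected set $\R^3\setminus(\overline{B_R}\cup\supp Y^i)$,
vanish at infinity, and have a negative interior minimum. By \eqref{eq:newton} and
Proposition~\ref{prop:dom},
\[
 \frac{k-k_0}{R+4}-\lambda(Y)\le\overline H_Y(R+4)\le M .
\]
Thus $E_k-E_{k-1}\ge(k-k_0)/(R+4)-M$. So at most $M(R+4)$ increments beyond $k_0$ are
negative, and each of them is at least $-M$.
\end{proof}

Let $F_{\mathrm{gc}}(n)$ be the infimum of $\E V(X)$ over all random finite configurations
with $\E X=n$, where the number of points may now be random. This grand-canonical
functional is studied in \cite{LLS20,DLN}.

\begin{theorem}[Equivalence of ensembles]\label{thm:gc}
If $\supp(n)\subset\overline{B_R}$, then
\[
 0\le F(n)-F_{\mathrm{gc}}(n)\le C\,(R+\ell)\,\ell^{-2}.
\]
\end{theorem}

\begin{proof}
The first inequality is trivial. Let $\ell=1$. Define $\hat v:=v$ on $\overline{B_R}$ and
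extend it harmonically to the exterior, with limit zero at infinity. Then $\hat v\le v$ is
continuous and superharmonic. Hence $\hat v=U^{\hat\nu}$ with
$\supp(\hat\nu)\subset\overline{B_R}$ and $\hat\nu(\R^3)\le N-1$. As $U^n$ is harmonic
outside $\overline{B_R}$, Theorem~\ref{thm:bound} and the maximum principle give
$|\hat v-U^n|\le C$. Therefore
$\Gamma_4*\hat\nu=\hat v-\eta_4*\hat v\le C+\Gamma_4*n\le C$. We apply
Lemma~\ref{lem:adding} to $\hat\nu$ with $k_0=N$. Since $\hat v+\kappa$ is admissible, we
have $E_N\ge N\kappa$. Thus every finite configuration satisfies
$V(X)\ge\int\hat v\dd X+N\kappa-C(R+1)$. It remains to take the expectation and to use
$\int\hat v\dd n+N\kappa=F(n)$.
\end{proof}

\section{Slowly varying densities and the local density approximation}\label{sec:lda}

We now turn to \eqref{eq:LDAintro} and work in the following setting.

\begin{assumption}\label{assu:slow}
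Let $\rho$ be a bounded probability density with compact support, and let
$\Omega\subset\R^3$ be a connected open set on which $\rho$ is positive and continuously
differentiable. For $N\ge2$, we set $R:=N^{1/3}$ and $n_N(x):=\rho(x/R)$.
\end{assumption}

Then \eqref{eq:ell} holds with a length $\ell$ that does not depend on $N$. The jellium
energy of a configuration $Y$ in a bounded background density $m$ is
\[
 J_m(Y):=V(Y)-\sum_jU^m(y_j)+D(m).
\]
We use the following known asymptotics. Part (a) is due to \cite{LLS18} and, in this
generality, to \cite{CP1}. The limit in (b) exists by \cite{LN}, and the equality of the two
constants is proved in \cite{CP2,LLS19}.

\begin{theorem}\label{thm:known}
There is a constant $c_0<0$ with the following properties.
\begin{enumerate}
\item[(a)] For every bounded probability density $\rho$ with compact support,
$F(n_N)-D(n_N)=c_0N\int\rho^{4/3}\dd x+o(N)$.
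\item[(b)] If $T$ is a tetrahedron of unit volume and $m_k:=\one_{k^{1/3}T}$, then\\
$\inf_{Y\in(\R^3)^k}J_{m_k}(Y)=c_0k+o(k)$ as $k\to\infty$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Local density approximation for the potential]\label{thm:lda}
Let Assumption~\ref{assu:slow} hold, let $v_N$ be any normalized potential for $n_N$, and
set
\[
 g_N(x):=\big(v_N-U^{n_N}\big)\big(N^{1/3}x\big).
\]
Then there is a bounded sequence of constants $\kappa_N$ such that
\[
 g_N-\kappa_N\to\tfrac43\,c_0\,\rho^{1/3}\quad\text{in }L^p(\Omega)
 \text{ for every }p<\infty .
\]
\end{theorem}

The proof differentiates the energy asymptotics along deformations, along which the energy
is semiconcave at the right order. Transporting particles and background together is a
known device for Coulomb gases, cf.\ \cite{LS}. Here, it is made possible by
Theorem~\ref{thm:sep}.

Fix concentric balls $B\Subset B'\Subset\Omega$. In the rest of this section, constants may
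depend on $\rho$, $B$, and $B'$, and $N$ is large. We drop the index $N$ from $n_N$ and $v_N$
and let $\PP$ solve \eqref{eq:P}.

\begin{lemma}[Semiconcavity]\label{lem:semi}
Let $\xi\colon\R^3\to\R^3$ be $1$-Lipschitz and vanish outside $RB'$. Suppose that either
\[
 \textup{(i)}\ \ \zeta=\xi\text{ and }\Lambda=1,\qquad\text{or}\qquad
 \textup{(ii)}\ \ \zeta=0\text{ and }|\xi|\le\Lambda\text{ with }\Lambda\ge1 .
\]
Put $\Phi:=\mathrm{id}+\eps\xi$ and $\Psi:=\mathrm{id}+\eps\zeta$. Then there is $c>0$ such that,
for $|\eps|\le c/\Lambda$,
\begin{equation}\label{eq:semi}
 \E\,J_{\Psi_\#n}(\Phi_\#X)\le F(n)-D(n)+\eps\int\xi\cdot\nabla(v-U^n)\dd n+C\Lambda^2\eps^2N .
\end{equation}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:sep}, there is $r\in(0,\frac12]$, independent of $N$, such that the points of
every $X\in\supp(\PP)$ are at least $8r$ apart. We take $c:=r$, fix $X\in\supp(\PP)$, and
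first show that $j(\eps):=J_{\Psi_\#n}(\Phi_\#X)$ satisfies
\begin{equation}\label{eq:jpp}
 |j''(\eps)|\le C\Lambda^2N .
\end{equation}
Let $\sigma$ be a smooth radial probability density supported in $B_r$, and let $W:=w-w*\sigma$,
which is supported in $B_r$, too. By Newton's theorem,
\begin{equation}\label{eq:smear}
 j(\eps)=D(f_\eps)-N D(\sigma)-\sum_i\int W\big(\Phi(x_i)-\Psi(y)\big)\dd n(y),
\end{equation}
where $f_\eps:=\sigma*\Phi_\#X-\Psi_\#n$. Each integral in \eqref{eq:smear} has a second
derivative bounded by $C\Lambda^2$. In case (i), this follows from $|\nabla^2W(z)|\le C|z|^{-3}$
and $|\xi(x_i)-\xi(y)|\le|x_i-y|$. In case (ii), it follows from $\nabla W\in L^1$ and the
Lipschitz continuity of $n$ near $RB'$.

For the first term in \eqref{eq:smear}, we use
$D(f_\eps)=\sup_\varphi\int(\varphi f_\eps-\frac1{8\pi}|\nabla\varphi|^2)\dd x$, where
$\varphi\in\dot H^1(\R^3)$, and substitute $\varphi=\psi\circ\Psi^{-1}$. This gives
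\[
 D(f_\eps)=2\pi\,\big\langle q_\eps,\mathcal A_\eps^{-1}q_\eps\big\rangle
\]
with
\begin{align*}
 q_\eps&:=\sum_i\sigma\big(\Psi(\cdot)-\Phi(x_i)\big)\det\nabla\Psi-n,\\
 \mathcal A_\eps&:=-\dv\big(\det\nabla\Psi\,(\nabla\Psi^\top\nabla\Psi)^{-1}\nabla\,\cdot\,\big)
 \colon\dot H^1\to\dot H^{-1}.
\end{align*}
The coefficients of $\mathcal A_\eps$ are uniformly elliptic and depend smoothly on $\eps$ in
$L^\infty$. Hence $\mathcal A_\eps^{-1}$ and its first two derivatives in $\eps$ are uniformly
bounded. The $i$-th summand of $q_\eps$ has integral one and is supported in $B_{4r}(x_i)$.
These balls are disjoint. For $s=1,2$, the function $\partial_\eps^sq_\eps$ therefore has mean
zero on each of them, vanishes elsewhere, and is bounded by $C\Lambda^s$. Poincar\'e's inequality
yields $\|\partial_\eps^sq_\eps\|_{\dot H^{-1}}\le C\Lambda^s\sqrt N$. Moreover,
$U^{f_0}=w*\sigma*X-U^n$ is bounded by Theorem~\ref{thm:sep}, so that $D(f_0)\le CN$. Thus
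$\|q_\eps\|_{\dot H^{-1}}\le C\sqrt N$, and \eqref{eq:jpp} follows from the product rule.

It remains to compute the expectations of $j(0)$ and $j'(0)$. Clearly, $\E j(0)=F(n)-D(n)$.
Differentiating the definition of $j$ gives
\[
 j'(0)=\sum_i\xi(x_i)\cdot\nabla\big(U^{X^i}-U^n\big)(x_i)-\int\zeta\cdot\nabla\big(U^X-U^n\big)\dd n .
\]
The last integral has expectation zero. By Rademacher's theorem, $v$ is almost surely
differentiable at all points $x_i$, and stability implies $\nabla U^{X^i}(x_i)=\nabla v(x_i)$.
Hence $\E j'(0)=\int\xi\cdot\nabla(v-U^n)\dd n$, and Taylor's formula gives \eqref{eq:semi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lda}]
Set $G:=v-U^n-\frac43c_0n^{1/3}$. We first show that
\begin{equation}\label{eq:claim}
 \sup_\xi\Big|\int\xi\cdot\nabla G\dd n\Big|=o(N),
\end{equation}
where $\xi$ ranges over all $1$-Lipschitz fields that vanish outside $RB$. All terms $o(N)$
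below are uniform in $\xi$. Fix $\delta>0$ and $\Lambda\ge1$, and let $\bar\xi$ be a
mollification of $\xi$ at radius $\Lambda$. Then $\bar\xi$ is $1$-Lipschitz, vanishes outside
$RB'$ for large $N$, and satisfies $|\xi-\bar\xi|\le\Lambda$ and $|\nabla^2\bar\xi|\le C/\Lambda$.

We begin with $\bar\xi$ and apply case (i) of Lemma~\ref{lem:semi}. The density $m:=\Psi_\#n$
equals $(n/\det\nabla\Psi)\circ\Psi^{-1}$. It coincides with $n$ outside $RB'$. In any
neighborhood of $RB'$ of fixed width, it has a Lipschitz constant of at most
$C(\Lambda^{-1}+R^{-1})$. Since translations are continuous in $L^2$, we obtain, for every
fixed $L$,
\[
 \sup_{|z|\le L}\|m(\cdot+z)-m\|_{L^2}\le\big(CL/\Lambda+o(1)\big)\sqrt N .
\]
Furthermore,
\[
 \int m^{4/3}\dd x=\int n^{4/3}(\det\nabla\Psi)^{-1/3}\dd x
 =\int n^{4/3}\dd x+\frac43\,\eps\int\bar\xi\cdot\nabla n^{1/3}\dd n+O(\eps^2N),
\]
where we expanded the determinant and integrated by parts. The points of $\Phi_\#X$ are
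uniformly separated, so Proposition~\ref{prop:jellium} bounds the left-hand side of
\eqref{eq:semi} from below. Combining this with Theorem~\ref{thm:known}(a) and using both signs
of $\eps$, we find, for $0<\eps\le c$,
\begin{equation}\label{eq:meso}
 \Big|\int\bar\xi\cdot\nabla G\dd n\Big|
 \le N\Big(C\eps+\frac{\delta+C_\delta/\Lambda+o(1)}{\eps}\Big).
\end{equation}

For the remainder, we apply case (ii) to $(\xi-\bar\xi)/2$. Now the background is $n$ itself, and
Proposition~\ref{prop:jellium} shows that the left-hand side of \eqref{eq:semi} is at least
$c_0\int n^{4/3}\dd x-o(N)$. Hence, for every $0<\eps'\le c/\Lambda$,
\[
 \Big|\int(\xi-\bar\xi)\cdot\nabla(v-U^n)\dd n\Big|\le C\Lambda^2\eps'N+\frac{o(N)}{\eps'} .
\]
As $\eps'$ is arbitrary and $|\nabla n^{1/3}|\le C/R$ on $RB'$, it follows that
$\int(\xi-\bar\xi)\cdot\nabla G\dd n=o(N)$ for fixed $\Lambda$. We add this to \eqref{eq:meso} and
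let $N\to\infty$, $\Lambda\to\infty$, $\delta\to0$, and $\eps\to0$, in this order. This proves
\eqref{eq:claim}.

Let $\gamma_N$ be the function $g_N-\frac43c_0\rho^{1/3}$ minus its mean over $B$. By
Theorem~\ref{thm:bound}, $|\gamma_N|\le C$. For $\theta\in W_0^{1,\infty}(B;\R^3)$, the field
$\xi(x):=R\,(\theta/\rho)(x/R)$ has a Lipschitz constant of at most $C\|\nabla\theta\|_\infty$.
Inserting it into \eqref{eq:claim} and integrating by parts gives
\begin{equation}\label{eq:dual}
 \Big|\int_B\gamma_N\dv\theta\dd x\Big|\le o(1)\,\|\nabla\theta\|_\infty
 \qquad\forall\,\theta\in W_0^{1,\infty}(B;\R^3).
\end{equation}
By Bogovskii's theorem \cite[Section~III.3]{Galdi}, there is $\theta\in H_0^1(B;\R^3)$ with
$\dv\theta=\gamma_N$ and $\|\nabla\theta\|_{L^2}\le C$. For $\tau>0$, Lipschitz truncation
\cite{DMS} provides $\theta_\tau\in W_0^{1,\infty}(B;\R^3)$ with
$\|\nabla\theta_\tau\|_\infty\le C\tau$ and $|\{\theta_\tau\ne\theta\}|\le C\tau^{-2}$. In
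particular, $\|\nabla(\theta-\theta_\tau)\|_{L^1}\le C/\tau$, and \eqref{eq:dual} yields
\[
 \int_B\gamma_N^2\dd x=\int_B\gamma_N\dv\theta_\tau\dd x+\int_B\gamma_N\dv(\theta-\theta_\tau)\dd x
 \le\tau\,o(1)+\frac C\tau .
\]
Thus $\gamma_N\to0$ in $L^2(B)$ for every ball $B\Subset\Omega$. Consequently, the means of
$g_N-\frac43c_0\rho^{1/3}$ over two overlapping balls differ by $o(1)$. Let $\kappa_N$ be the mean
over one fixed ball. Since $\Omega$ is connected, the asserted convergence holds in
$L^2_{\mathrm{loc}}(\Omega)$. It extends to $L^p(\Omega)$, because $\Omega$ is bounded and the
functions $g_N$ are uniformly bounded.
\end{proof}

\begin{remark}
Theorem~\ref{thm:lda} does not assert uniform convergence, and it does not identify the constants
$\kappa_N$, which compare the potential in $\Omega$ with its value at infinity. We leave both
questions open. Note also that, under Assumption~\ref{assu:slow}, Theorem~\ref{thm:gc} gives
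$F(n_N)-F_{\mathrm{gc}}(n_N)=O(N^{1/3})$, whereas the exchange-correlation energy is of order $N$.
\end{remark}

\appendix

\section{Lower bound for the jellium energy}\label{sec:jellium}

The following estimate localizes Theorem~\ref{thm:known}(b) by the method of Graf and Schenker,
as it is done for the uniform electron gas in \cite{LLS18}.

\begin{proposition}\label{prop:jellium}
Given $A\ge1$ and $\delta>0$, there are $L_\delta$ and $C_\delta$ such that the following holds for
all sufficiently large $N$. If $0\le m\le A$ is supported in $B_{AN^{1/3}}$ and $Y$ consists of $N$
points with mutual distances at least $1/A$, then
\[
 J_m(Y)\ge c_0\int m^{4/3}\dd x-\delta N
 -C_\delta\sqrt N\sup_{|z|\le L_\delta}\|m(\cdot+z)-m\|_{L^2}.
\]
\end{proposition}

\begin{proof}
Constants may depend on $A$. Let $T$ be a tetrahedron of unit volume and $L\ge1$. For a rigid
motion $\omega$, put $T_\omega:=\omega(LT)$. Let $\mathrm{d}\omega$ be the Haar measure,
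normalized by $\int\one_{T_\omega}(x)\dd\omega=1$, and define
$\chi(x-y):=\int\one_{T_\omega}(x)\one_{T_\omega}(y)\dd\omega$. By \cite{GS}, the kernel
$(1-\chi)w$ is continuous and positive definite, and its value at the origin is $C/L$. Testing it
with $Y-m$ and removing the diagonal gives
\begin{equation}\label{eq:GS}
 J_m(Y)\ge\int J_{m\one_{T_\omega}}(Y_\omega)\dd\omega-\frac{CN}{L},
\end{equation}
where $Y_\omega$ is the restriction of $Y$ to $T_\omega$. The integrand is non-negative if
$T_\omega$ does not meet $\supp(m)$. The remaining motions form a set $\mathcal O$ of measure at
most $CN/L^3$, provided that $N\ge L^3$.

Fix $\omega\in\mathcal O$ and let $\bar m$ be the mean of $m$ over $T_\omega$. Put
$k:=\lfloor\bar mL^3\rfloor$ and $\mu:=k/L^3$. Then
\[
 J_{m\one_{T_\omega}}(Y_\omega)-J_{\mu\one_{T_\omega}}(Y_\omega)
 =-\int_{T_\omega}(m-\mu)\Big(U^{Y_\omega}-\tfrac12U^{(m+\mu)\one_{T_\omega}}\Big)\dd x .
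\]
By separation, $Y_\omega$ has at most $CL^3$ points. Hence the bracket has $L^1(T_\omega)$-norm at
most $CL^5$, and its $L^2(T_\omega)$-norm is bounded by a constant $C_L$. Since
$0\le\bar m-\mu\le L^{-3}$, the right-hand side is at least
$-CL^2-C_L\|m-\bar m\|_{L^2(T_\omega)}$.

Next, we apply Lemma~\ref{lem:adding} to $\nu=\mu\one_{T_\omega}$ with $k_0=k$ and rescale
Theorem~\ref{thm:known}(b). This gives
\[
 J_{\mu\one_{T_\omega}}(Y_\omega)\ge\inf_{Z\in(\R^3)^k}J_{\mu\one_{T_\omega}}(Z)-CL
 =\mu^{1/3}k\,(c_0+e_k)-CL
\]
with a fixed sequence $e_k\to0$. As $k\le AL^3$, we have $\mu^{1/3}k|e_k|=o(L^3)$ uniformly in
$\omega$ as $L\to\infty$. Because $c_0<0$ and $\mu\le\bar m$, Jensen's inequality yields
$c_0\mu^{1/3}k=c_0\mu^{4/3}L^3\ge c_0\int_{T_\omega}m^{4/3}\dd x$. Altogether,
\[
 J_{m\one_{T_\omega}}(Y_\omega)\ge c_0\int_{T_\omega}m^{4/3}\dd x-o(L^3)
 -C_L\|m-\bar m\|_{L^2(T_\omega)} .
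\]
We integrate this over $\mathcal O$ and insert it into \eqref{eq:GS}. For $L$ large enough, the
terms $o(L^3)$ and $CN/L$ contribute at most $\delta N$. Finally, with $L_\delta$ the diameter of
$LT$,
\begin{align*}
 \int\|m-\bar m\|_{L^2(T_\omega)}^2\dd\omega
 &\le L^{-3}\iint\chi(x-y)\,|m(x)-m(y)|^2\dd x\dd y\\
 &\le\sup_{|z|\le L_\delta}\|m(\cdot+z)-m\|_{L^2}^2,
\end{align*}
since $\int\chi\dd x=L^3$. The Cauchy--Schwarz inequality on $\mathcal O$ completes the proof.
\end{proof}

\end{document}
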